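# Short recurrences suffice: well-conditioned Krylov bases and near-optimal residuals for every matrix

Claude

*Autonomous unpublished manuscript*

## Abstract

For a general $n\times n$ matrix, the known provably stable methods for building an $m$-dimensional Krylov basis spend order $nm^2$ operations on orthogonalization. We show that three-term recurrences suffice.

First, after a tiny random perturbation that can be applied in $O(n)$ time, the two-sided Lanczos process with a random shadow vector has polynomially conditioned bases for every matrix. At every step, the BiCG and QMR residuals are within a polynomial factor of the GMRES residual. Without a perturbation, every short recurrence can be exponentially ill conditioned.

Second, we give a transpose-free floating-point algorithm that matches the $m$-step GMRES residual up to a factor $1+\varepsilon$ and a pseudospectral sensitivity term. It uses $4m$ matrix–vector products, $O(nm)$ further operations, $O(n)$ storage and logarithmically many bits of precision, plus an overhead polynomial in $m$, $1/\varepsilon$ and the number of bits. Rounding errors may be adversarial.

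## 1. Introduction

### 1.1 Previous results

Randomized Gram–Schmidt [3] and the randomized Householder QR of Grigori and Timsit [14] rest on the observation that Krylov methods need only a well-conditioned basis. These algorithms reduce constants and communication. They still take $\Theta(nm^2)$ operations and $nm$ storage, like classical backward stable GMRES [10]. The stability theorems of [14] also neglect correlations between the sketch and the rounding errors.

Nakatsukasa and Tropp [18] showed that sketching removes the $nm^2$ term once a good basis is available. They wrote:

> "we are not aware of any fast, universal procedure for constructing a Krylov subspace basis with full numerical rank, short of strategies that perform costly full orthogonalization."

Truncated Arnoldi, Newton bases [2] and sketch-and-select Arnoldi [15] are fast, but have no general polynomial bound on their conditioning.

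Behind this lies an older question, posed in Chapter 6 of Greenbaum's book [13]: is there a short recurrence for a near-optimal approximation? Faber and Manteuffel [11] ruled out exactly optimal short recurrences outside a narrow class of matrices. The two-sided Lanczos process, which underlies BiCG and QMR, has a three-term recurrence but can break down or nearly break down. Exact breakdown is nongeneric [17]. The standard comparison of QMR with GMRES [13, Ch. 5] involves the condition number of the Lanczos basis, for which I know of no previous general bound.

In floating point, the model to aim for is the Hermitian theory. There, orthogonality is lost only when an eigenpair converges (Paige [20]), and convergence is governed by tiny neighbourhoods of the eigenvalues (Greenbaum [12]).

We also need a fast perturbation that regularizes eigenvectors. Dense Gaussian perturbations give polynomial eigenvector conditioning [4]. Sparse ones give polynomial bounds with $n^{1+\alpha}$ entries, and quasipolynomial bounds with $O(n\log^6n)$ entries [21]. The perturbation of [8] uses $O(n)$ random numbers but controls only the smallest singular value. The deterministic construction of [9] takes roughly cubic time.

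### 1.2 Notation

Throughout, $A\in\mathbb C^{n\times n}$, $\|A\|\le1$, $\|b\|=1$, $1\le m<n$ and $0<\delta\le1/100$. Unmarked norms are Euclidean or spectral, and $\kappa$ is the spectral condition number. We write $\mathrm{poly}(x)$ for a quantity at most $x^{O(1)}$, with a computable absolute exponent.

Let $\mathcal P_k$ be the polynomials of degree at most $k$, and let $\|p\|_\Omega=\sup_\Omega|p|$. We write $\mathbb D(a,r)$ for a closed disc and $\Omega^{+r}=\Omega+\mathbb D(0,r)$. The Krylov spaces and pseudospectra are
$$\mathcal K_j(A,b)=\{p(A)b:p\in\mathcal P_{j-1}\},\qquad \Lambda_\eta(A)=\{z:\sigma_{\min}(z-A)\le\eta\}.$$

### 1.3 New results

**Theorem 1 (regularization in linear time).** There are a random matrix $E$ and a random vector $g$, with distribution depending only on $n$ and $\delta$, such that $\|E\|,\|g\|\le\delta$. Both $E$ and $E^*$ can be applied in $O(n)$ operations and storage. Put
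$$M=A+E,\qquad \tilde b=b+g.$$
For every $A$ and $b$, with probability at least $1-\delta$, the matrix $M=X\operatorname{diag}(\lambda)X^{-1}$ has simple spectrum. Moreover, when $X$ has unit columns,
$$\|X^{-1}\|,\quad |\lambda_i|^{-1},\quad |(X^{-1}\tilde b)_i|^{-1}\ \le\ \mathrm{poly}(n/\delta)\qquad\text{for all }i.$$

The construction uses graphs that depend only on $n$. They can be built once in time $n\,\mathrm{polylog}\,n$, which is not counted below.

**Theorem 2 (exact arithmetic).** Run the two-sided Lanczos process on $(M,\tilde b)$ with an independent standard complex Gaussian shadow vector $c$. With probability at least $1-4\delta$, neither this process nor BiCG breaks down. The matrix $V_j$ of the first $j$ normalized Lanczos vectors and the residuals for $Mx=\tilde b$ then satisfy, simultaneously for all $j\le n$,
$$\kappa(V_j)\le\mathrm{poly}(n/\delta),\qquad 
\|r_j^{\rm BiCG}\|,\ \|r_j^{\rm QMR}\|\le \mathrm{poly}(n/\delta)\,\|r_j^{\rm GMRES}\|.$$

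Each step costs one product with each of $A$ and $A^*$, and $O(n)$ further operations. Thus, up to backward error $\delta$ and polynomial factors, both questions above have a positive answer. Proposition 8 shows that the conditioning bound fails for every short recurrence if no perturbation is allowed.

**Floating-point model.** Operations on $n$-vectors follow the standard model with unit roundoff $u$ and no overflow or underflow. A product $Av$ is returned with error at most $\mathrm{poly}(n)\,u\|v\|$. Within these bounds, errors may depend arbitrarily on all random choices made so far.

Computations on small objects are done in exact rational arithmetic. Their cost, in bit operations and in bits of storage, is called the *overhead*. Parameters such as $\delta$ are taken to be rationals of logarithmic bit length.

**Theorem 3 (a stable three-term recurrence).** Let $0<r\le\delta$, and let $K$ be the union of the discs of radius $r$ about the eigenvalues of $M$. There is a randomized algorithm using

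- $O(\log(n/r))$ bits of precision,
- at most $3m$ products with $A$ and none with $A^*$,
- $O(nm)$ further floating-point operations, and overhead $\mathrm{poly}(m\log(n/r))$.

It finds a three-term recurrence for polynomials $p_0,\dots,p_m$ with $\deg p_j=j$. It runs this recurrence to compute an approximation $\widehat V$ to $V=[p_0(M)\tilde b,\dots,p_m(M)\tilde b]$. With probability at least $0.9$, the following hold for some $L=\mathrm{poly}(n/r)$.

1. $\|V\|\le\mathrm{poly}(n/\delta)$ and $\|\widehat V-V\|\le r/L$.
2. Every $p=\sum_j y_jp_j\in\mathcal P_m$ has $\|y\|\le L\|p\|_K$. Hence $\|\widehat Vy-p(M)\tilde b\|\le r\|p\|_K$.
3. Either $\kappa(\widehat V)\le\mathrm{poly}(n/r)$, or $\mathcal K_m(M,\tilde b)$ contains a unit vector $v$ with $\|Mv-\lambda v\|\le\mathrm{poly}(n/\delta)\,r$ for some eigenvalue $\lambda$ of $M$.

Parts 2 and 3 are analogues, for arbitrary matrices, of the theorems of Greenbaum and Paige. The last theorem refers only to the original data $A$ and $b$.

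**Theorem 4 (GMRES with linear work per step).** Let $0<\varepsilon,\eta\le1/2$. There is a randomized algorithm that, with probability at least $0.9$, returns $\hat x$ with
$$\|b-A\hat x\|\le\min_{p\in\mathcal P_m,\ p(0)=1}\Big[(1+\varepsilon)\|p(A)b\|+\eta\big(1+\|p\|_{\Lambda_\eta(A)}\big)\Big].$$
It uses $O(\log\frac n{\varepsilon\eta})$ bits of precision, at most $4m$ products with $A$, and $O(nm)$ further floating-point operations. It stores $O(n)$ floating-point numbers. The overhead is $\mathrm{poly}(\frac m\varepsilon\log\frac n\eta)$.

The minimum of $\|p(A)b\|$ alone is the exact GMRES residual. Nothing is assumed about normality, diagonalizability or the location of the spectrum.

**Scope.** The exponents are not optimized, and I make no claim of practical efficiency. The saving over $nm^2$ requires $n$ to be large compared with the overhead.

Theorems 3 and 4 concern a new algorithm, and do not analyse textbook BiCG in floating point. Like conjugate gradients without reorthogonalization, this algorithm may lag behind fully orthogonalized GMRES when the optimal polynomial is enormous on $\Lambda_\eta(A)$.

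## 2. Proof of Theorem 1

We construct $O(n)$ rank-one directions such that every pair of left and right eigenvectors is sensitive to at least one of them. An area argument then bounds all the eigenvalue condition numbers.

### 2.1 A numerically robust code

There are absolute constants $\nu\in(0,1)$ and $\Delta\ge4$ for which the following explicit graphs exist, for $N$ a power of two.

**(G1)** If $\nu N\ge1$, a bipartite graph with $N$ left vertices of degree $\Delta$ and $N/2$ right vertices of degree at most $4\Delta$. Every set $J$ of at most $\nu N$ left vertices has at least $\frac78\Delta|J|$ neighbours.

**(G2)** A bounded-degree graph on $4N$ vertices, with all loops, in which any two sets of more than $\nu N$ vertices are joined by an edge.

For (G1), take a lossless expander of [7] with $N/4$ right vertices. Split each right vertex into vertices of degree at most $4\Delta$. This adds at most $N/4$ vertices and cannot reduce expansion. Then pad with isolated vertices. For (G2), apply the expander mixing lemma to a spectral expander of large constant degree [16].

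Let $B_N$ be $1/\Delta$ times the $N/2\times N$ adjacency matrix of (G1). Then $\|B_Nx\|_1\le\|x\|_1$ for all $x$. Also, as in [6],
$$\|B_Nx\|_1\ge\tfrac34\|x\|_1\quad\text{if $x$ has at most $\nu N$ nonzero entries.}\tag{1}$$

To see this, list the support of $x$ by decreasing modulus, and list its edges in the same order. Call an edge a repeat if its right endpoint has appeared earlier. The first $i$ vertices produce at most $\Delta i/8$ repeats. Give each edge leaving vertex $i$ the weight $|x_i|/\Delta$. By summation by parts, the repeats have total weight at most $\|x\|_1/8$. The triangle inequality at each right vertex now gives (1).

Following Spielman's linear-time code [22], define real $4N\times N$ matrices $C_N$. If $\nu N<1$, put $C_Nx=(x,0,0,0)$. Otherwise put
$$C_Nx=(x,\ v,\ B_{2N}v),\qquad v=C_{N/2}B_Nx.$$
Both $C_N$ and $C_N^T$ can be applied in $O(N)$ operations, and $\|C_N\|_{1\to1}\le2N-1$.

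**Lemma 5.** Let $\theta_N=(32\Delta)^{-\log_2N}$. For every $x\in\mathbb C^N$, more than $\nu N$ entries of $C_Nx$ have modulus at least $\theta_N\|x\|_1$.

*Proof.* Normalize so that $\|x\|_1=1$. If $\nu N<1$, the largest entry of $x$ suffices. Otherwise $N\ge2$ and $\theta_N\le1/(4N)$, and we argue by induction.

If more than $\nu N$ entries of $x$ have modulus at least $1/(4N)$, we are done. If not, $x$ is the sum of a vector with at most $\nu N$ nonzero entries and a vector of $\ell_1$ norm at most $1/4$. By (1), $\|B_Nx\|_1\ge\frac9{16}-\frac14>\frac14$.

Put $t=\theta_{N/2}/4$, so that $\theta_N=t/(8\Delta)$. Let
$$I=\{i:|v_i|\ge t\},\qquad J=\{i:|v_i|\ge\theta_N\}\supseteq I.$$
By induction, $|I|>\nu N/2$. If $|J|>\nu N$, we are done.

Otherwise $|J|\le\nu N<2|I|$. By expansion, at most $\Delta|J|/4<\Delta|I|/2$ edges from $J$ share their right endpoint with another edge from $J$. So more than $\Delta|I|/2>\nu N$ right vertices receive exactly one edge from $J$, with that edge coming from $I$. At each such vertex, $B_{2N}v$ has modulus at least
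$$(t-4\Delta\theta_N)/\Delta=t/(2\Delta)\ge\theta_N.\qquad\square$$

### 2.2 The perturbation

Let $N$ be the least power of two with $N\ge n$. Let $C$ consist of the first $n$ columns of $C_N$, and denote its rows by $c_a^T$. For each ordered edge $f=(a,a')$ of (G2), put $E_f=c_ac_{a'}^T$. Lemma 5 and (G2) give
$$\max_f|y^*E_fx|\ge\theta_N^2\|x\|\|y\|\qquad\text{for all }x,y\in\mathbb C^n.\tag{2}$$
The loops supply all the diagonal matrices $e_ie_i^T$.

Let $d_0$, the $d_f$ and the entries of a vector $g_0$ be independent and uniform on the square $[-1,1]+\mathrm i[-1,1]$. Set
$$E=s\Big(d_0I+\sum_fd_fE_f\Big),\qquad g=sg_0.$$
Here $s=\delta/\mathrm{poly}(n)$ is chosen so that $\|E\|,\|g\|\le\delta$ always. The sum equals $C^TGC$ for a matrix $G$ with $O(n)$ nonzero entries, which gives the claimed cost.

**Simple spectrum.** For fixed $d_0$, the discriminant of $M$ is a polynomial in the $d_f$. It is not identically zero, because these variables can make the diagonal entries arbitrarily far apart while the other entries stay fixed. So the spectrum is almost surely simple.

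**Eigenvectors.** Let $x_i$ be the unit columns of $X$, and let $y_i^*$ be the rows of $X^{-1}$. First-order perturbation theory gives $\partial\lambda_i/\partial d_f=s\,y_i^*E_fx_i$. By (2),
$$\|X^{-1}\|_F^2\le\frac1{s^2\theta_N^4}\sum_f\sum_i\Big|\frac{\partial\lambda_i}{\partial d_f}\Big|^2.\tag{3}$$

Fix all variables except $\zeta=d_f$. Since $E_f$ has rank at most one,
$$\det(z-M)=\varphi(z)+\zeta\psi(z)$$
with $\varphi$ monic. Hence every $z$ other than a root of $\varphi$ is an eigenvalue for at most one value of $\zeta$.

Where the spectrum is simple, the eigenvalues are locally holomorphic in $\zeta$, with real Jacobians $|\lambda_i'(\zeta)|^2$. They always lie in $\mathbb D(0,2)$. The area formula, applied over the square, therefore gives
$$\int\sum_i|\lambda_i'(\zeta)|^2\,d^2\zeta\ \le\ \operatorname{area}\mathbb D(0,2)=4\pi .$$
The density of $\zeta$ is $1/4$, so (3) gives
$$\mathbb E\|X^{-1}\|_F^2=O(n)\,s^{-2}\theta_N^{-4}=\mathrm{poly}(n/\delta).$$
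Markov's inequality bounds $\|X^{-1}\|$ with probability $1-\delta/2$.

**Remaining bounds.** The variable $d_0$ translates the spectrum, so $\Pr(\min_i|\lambda_i|\le t)\le n(t/s)^2$.

Since $\|y_i\|\ge1$, some entry of $y_i$ has modulus at least $n^{-1/2}$. Conditioning on everything except the corresponding entry of $g$ gives $\Pr(|y_i^*\tilde b|\le t)\le n(t/s)^2$. A union bound with $t=1/\mathrm{poly}(n/\delta)$ completes the proof. $\square$

Let $\Sigma$ be the spectrum of $M$. Theorem 1 provides a known number $\Gamma=\mathrm{poly}(n/\delta)$, with $\Gamma\ge1$, such that on its event
$$\|p\|_\Sigma\le\Gamma\|p(M)\tilde b\|,\qquad\|p(M)\|\le\Gamma\|p\|_\Sigma\qquad\text{for every polynomial }p.\tag{4}$$

## 3. Proof of Theorem 2

The next lemma is the central estimate. It bounds the kernels of formal orthogonal polynomials with random weights, with no dependence on the positions of the nodes. The use of one- and two-site perturbations is in the spirit of the Aizenman–Molchanov resolvent bound [1].

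**Lemma 6.** Let $z_1,\dots,z_n\in\mathbb C$ be distinct, and let $\mu_1,\dots,\mu_n$ be nonzero. Let $\xi_1,\dots,\xi_n$ be independent complex random variables with
$$\Pr(|\xi_i-a|\le1/t)\le q\quad\text{for all }i\text{ and all }a\in\mathbb C.$$
Let $U_j=(z_i^{k})_{1\le i\le n,\,0\le k<j}$ and $H_j=U_j^T\operatorname{diag}(\mu_i\xi_i)U_j$.

With probability at least $1-2n^3q$, all of $H_1,\dots,H_n$ are invertible, and the matrices $Q^{(j)}=U_jH_j^{-1}U_j^T$ satisfy
$$|\mu_i\mu_l|\,|Q^{(j)}_{il}|^2\le2t^2\qquad\text{for all }i,l,j.$$

*Proof.* Fix $j$. By the Cauchy–Binet formula, $D=\det H_j$ is a nonzero polynomial in $\xi$ that is affine in each variable. Conditioning on one variable at a time shows that $\Pr(D=0)\le nq$.

Let $F$ be any polynomial that is affine in $\xi_i$, and write $\partial_i=\partial/\partial\xi_i$. Given the other variables, $F=\alpha\xi_i+\beta$. The event $|\partial_iF|>t|F|$ forces $\alpha\ne0$ and $|\xi_i+\beta/\alpha|<1/t$. It therefore has probability at most $q$.

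Apply this to $F=D$ and to $F=\partial_lD$ for $l\ne i$. Except with probability $(n+n^2)q$, we have $D\neq0$ and
$$|\partial_iD|\le t|D|,\qquad|\partial_i\partial_lD|\le t^2|D|\qquad\text{for all }i\ne l.$$

Write $Q=Q^{(j)}$. By the matrix determinant lemma, adding $h$ to $\xi_i$ and $h'$ to $\xi_l$ multiplies $D$ by
$$(1+h\mu_iQ_{ii})(1+h'\mu_lQ_{ll})-hh'\mu_i\mu_lQ_{il}Q_{li}.$$
The matrix $Q$ is complex symmetric, so $Q_{il}Q_{li}=Q_{il}^2$. Comparing coefficients gives
$$\mu_iQ_{ii}=\frac{\partial_iD}D,\qquad
\mu_i\mu_lQ_{il}^2=\frac{\partial_iD}D\cdot\frac{\partial_lD}D-\frac{\partial_i\partial_lD}D .$$
This proves the bound for one $j$. A union bound over $j$ finishes the proof. $\square$

*Proof of Theorem 2.* Condition on a pair $(M,\tilde b)$ satisfying Theorem 1. Put $\mu=X^{-1}\tilde b$, $\xi^T=c^*X$ and $\sigma=1/\|X^{-1}\|$.

The vector $\xi$ is complex Gaussian with covariance at least $\sigma^2I$. It is therefore distributed as $\xi'+\sigma\zeta$, where $\zeta$ is standard Gaussian and independent of $\xi'$. Conditionally on $\xi'$, Lemma 6 applies with $z_i=\lambda_i$ and $q=(\sigma t)^{-2}$. We take $t=\sigma^{-1}\sqrt{2n^3/\delta}$, so that it fails with probability at most $\delta$. Also $\|c\|^2\le n/\delta$ with probability at least $1-\delta$.

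**The projectors.** The right and left Krylov matrices are
$$[\tilde b,\dots,M^{j-1}\tilde b]=X\operatorname{diag}(\mu)U_j,\qquad
[c,\dots,(M^*)^{j-1}c]^*=U_j^T\operatorname{diag}(\xi)X^{-1}.$$
So $H_j$ is the moment matrix $(c^*M^{k+l}\tilde b)_{0\le k,l<j}$. Invertibility of all the $H_j$ is exactly the condition that the Lanczos process does not break down.

The projector onto $\mathcal K_j(M,\tilde b)$ along $\mathcal K_j(M^*,c)^\perp$ is
$$\Pi_j=X\operatorname{diag}(\mu)\,Q^{(j)}\operatorname{diag}(\xi)\,X^{-1}.$$
Theorem 1 and Lemma 6 bound every factor, so $\|\Pi_j\|\le\mathrm{poly}(n/\delta)$ for all $j$.

**The basis.** Scale the right and left Lanczos vectors so that $\|v_i\|=1$ and $W_j^*V_j=I$. Then $\Pi_j=V_jW_j^*$, and with $\Pi_0=0$,
$$\|w_j\|=\|v_jw_j^*\|=\|\Pi_j-\Pi_{j-1}\|.$$
Hence $\kappa(V_j)\le\|V_j\|_F\|W_j\|_F\le\mathrm{poly}(n/\delta)$.

**QMR.** For $j<n$, QMR minimizes the norm of the coordinates of the residual in the basis $V_{j+1}$. Its residual is thus within a factor $\kappa(V_{j+1})$ of the minimum. At $j=n$ it is zero.

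**BiCG.** Repeat the projector argument with $M\tilde b$ in place of $\tilde b$, that is, with $\lambda_i\mu_i$ in place of $\mu_i$. This costs a further $\delta$ in probability. It shows that the shifted moment matrices are invertible, which excludes pivot breakdown. It also bounds the projector $\Pi_j'$ onto $M\mathcal K_j(M,\tilde b)$ along $\mathcal K_j(M^*,c)^\perp$.

The BiCG residual is the unique element of $\tilde b+M\mathcal K_j(M,\tilde b)$ orthogonal to $\mathcal K_j(M^*,c)$. The GMRES residual lies in the same affine space, so
$$r_j^{\rm BiCG}=(I-\Pi_j')\,r_j^{\rm GMRES}.\qquad\square$$

## 4. Proof of Theorem 3

Lanczos polynomials can be small at an eigenvalue and huge next to it, which amplifies rounding errors. We instead apply Lemma 6 to artificial nodes that control polynomials on a neighbourhood of the spectrum.

The spectrum is unknown, so the nodes are learned from sketches. The key fact is that information about degree $k$ suffices to build a stable recurrence of degree $2k$.

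Assume (4), and recall that $K=\Sigma^{+r}\subset\mathbb D(0,3)$.

### 4.1 Polynomial inequalities

Define the divided difference and the extremal function by
$$(\nabla_ap)(z)=\frac{p(z)-p(a)}{z-a},\qquad
\Phi_k(z)=\max\{|p(z)|:p\in\mathcal P_k,\ \|p\|_K\le1\}\ge1.$$
We use Bernstein's inequality: $\|p'\|_D\le(k/r)\|p\|_D$ for $p\in\mathcal P_k$ and a disc $D$ of radius $r$.

**Lemma 7.** Let $k\ge1$.

(a) If $\Omega$ is a bounded union of discs of radius $r$, $q\in\mathcal P_k$ and $a\in\mathbb C$, then $\|q\|_\Omega\le(8k/r)\|(z-a)q\|_\Omega$. This holds for every $r>0$.

(b) $\Phi_k(z+\zeta)\le e^{k|\zeta|/r}\Phi_k(z)$.

(c) $\Phi_{2k}(z)\le(200k^2/r)\,\Phi_k(z)^2$.

*Proof.* (a) It suffices to treat one disc $D$. Take a segment of length $r/(2k)$ in $D$ that starts at a maximum point of $|q|$. By Bernstein's inequality, $|q|\ge\|q\|_D/2$ on this segment. One of its endpoints is at distance at least $r/(4k)$ from $a$.

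(b) If $\|p\|_K\le1$, then $|p^{(l)}(z)|\le\Phi_k(z)\|p^{(l)}\|_K\le\Phi_k(z)(k/r)^l$. Sum the Taylor series.

(c) Choose Fekete points $z_1,\dots,z_k\in K$, that is, points maximizing the modulus of the Vandermonde determinant. Their Lagrange polynomials satisfy $\|\ell_i\|_K\le1$.

Let $\omega$ be a multiple of $\prod_i(z-z_i)$ with $\|\omega\|_K=1$. Then $\ell_i=\omega/((z-z_i)\omega'(z_i))$. Evaluating at a point of $K$ where $|\omega|=1$ gives $1/|\omega'(z_i)|\le6$.

Let $p\in\mathcal P_{2k}$ with $\|p\|_K\le1$. Since $\sum_i\ell_i=1$,
$$p=\sum_ip(z_i)\ell_i+\omega q,\qquad q=\sum_i\frac{\nabla_{z_i}p}{\omega'(z_i)}.$$
The first identity forces $\deg q\le k$. By (a), $\|\nabla_{z_i}p\|_K\le32k/r$, so $\|q\|_K\le192k^2/r$. Hence
$$|p(z)|\le k\Phi_k(z)+(192k^2/r)\Phi_k(z)^2.\qquad\square$$

### 4.2 Two standard tools

**Sketching** [19]. Let $0<\varepsilon\le1$; for Theorem 3 take $\varepsilon=1$. A CountSketch matrix $S$ has one random sign in a random row of each column. It can be applied in $O(n)$ operations, and $\|S\|\le\sqrt n$. With $O(m^2/\varepsilon^2)$ rows, it satisfies with probability at least $0.99$
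$$(1+\varepsilon)^{-1}\|v\|\le\|Sv\|\le(1+\varepsilon)\|v\|\qquad\text{for all }v\in\mathcal K_{m+1}(M,\tilde b).\tag{5}$$
For complex vectors, apply the real result to the span of the real and imaginary parts.

We use (5) only on this exact Krylov space, which does not depend on $S$. This is why no independence between $S$ and the rounding errors is needed.

**Real algebraic feasibility** [5, Ch. 13]. Consider a fixed number of polynomial inequalities with rational coefficients, in a fixed number of real variables. Their feasibility can be decided in time polynomial in the degree and the bit length.

### 4.3 One stage of the algorithm

Call $Z$ a *$k$-enclosure* if
$$\Sigma\subset Z\subset\mathbb D(0,2)\qquad\text{and}\qquad\Phi_k\le18\Gamma^2/r\ \text{ on }Z.$$
Our enclosures are cut out of $\mathbb D(0,2)$ by at most one polynomial inequality in $\operatorname{Re}z$ and $\operatorname{Im}z$. It has degree at most $2m$ and bit length $\mathrm{poly}(m\log(n/r))$. The disc $\mathbb D(0,2)$ is a $1$-enclosure, because $\Phi_1\le1+4/r$ there.

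A stage receives a $k'$-enclosure $Z$ and a degree $k\le\min(2k',m)$. It produces a recurrence of degree $k$ and a $k$-enclosure. Put $\rho=r/(3m)$ and $h=\rho/(4m)$.

#### Step 1: choose nodes

We find a set $\mathcal N=\{z_0,\dots,z_k\}\subset Z^{+3\rho}$ of points of the grid $h(\mathbb Z+\mathrm i\mathbb Z)$ whose Lagrange polynomials satisfy $|\ell_i|\le4$ on $Z^{+\rho}$.

By bisection and feasibility tests, find a grid cell meeting $Z$. Start with $k+1$ consecutive grid points beginning at a corner of this cell.

Now test whether $|\ell_i(z)|\ge4$ for some $i$ and some $z\in Z^{+\rho}$. For each $i$, this is a feasibility problem in four real variables. If such a $z$ exists, find a grid cell containing one by bisection. Let $D$ be the disc of radius $\rho$ about a corner of that cell. Then $z\in D\subset Z^{+3\rho}$.

Every point of $D$ is within $\sqrt2h$ of a grid point of $D$. By Bernstein's inequality, one of the $O(m^2)$ grid points of $D$ has $|\ell_i|\ge\|\ell_i\|_D/2\ge2$. Replace $z_i$ by that point, and repeat.

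Each replacement at least doubles the modulus of the Vandermonde determinant. This modulus lies between $h^{k(k+1)/2}$ and $6^{k(k+1)/2}$. So the process stops after $O(m^2\log(1/h))$ replacements.

For $p\in\mathcal P_k$ we now have
$$\|p\|_{Z^{+\rho}}\le4(k+1)\|p\|_{\mathcal N},\qquad
\|p\|_{\mathcal N}\le e\cdot\frac{200m^2}r\Big(\frac{18\Gamma^2}r\Big)^2\|p\|_K.\tag{6}$$
The first bound is Lagrange interpolation. The second follows from Lemma 7(c) and (b), because $k\le2k'$ and $3\rho k/r\le1$.

#### Step 2: choose the recurrence

Draw fresh independent weights $\xi_i$, uniform on $\{1,\dots,R\}$, where $R=200(m+1)^4$. Apply Lemma 6 to the $k+1$ nodes with $\mu_i=1$, $t=3$ and $q=1/R$. It fails with probability at most $1/(100(m+1))$.

When it succeeds, the bilinear form $\sum_i\xi_if_1(z_i)f_2(z_i)$ has orthogonal polynomials $p_0=1,p_1,\dots,p_k$ with $\deg p_j=j$. Divide each by a nodal value of largest modulus, so that $\|p_j\|_{\mathcal N}=1$. Multiplication by $z$ is symmetric for this form, so
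$$\beta_jp_{j+1}=(z-\alpha_j)p_j-\gamma_jp_{j-1}\qquad(0\le j<k),\tag{7}$$
with $p_{-1}=0$, $\gamma_0=0$ and $\beta_j\ne0$.

Write $p=\sum_jy_j(p)p_j$ for $p\in\mathcal P_k$. Truncation of this expansion to its first $j$ terms acts on nodal values as the matrix $Q^{(j)}\operatorname{diag}(\xi)$. Its entries have modulus at most $5R$. Subtracting consecutive truncations gives
$$|y_j(p)|\le10(k+1)R\,\|p\|_{\mathcal N}.\tag{8}$$

In particular $|\alpha_j|,|\beta_j|,|\gamma_j|\le\mathrm{poly}(n)$, because $\|zp_j\|_{\mathcal N}\le3$. From (4), (6) and (8),
$$\|y(p)\|\le L\|p\|_K,\qquad\|p_j(M)\|\le4(m+1)\Gamma.\tag{9}$$
Here $L=\mathrm{poly}(n/r)$ is known in advance, is at least $1$, and is the same at every stage.

#### Step 3: run the recurrence in floating point

The computed vectors satisfy
$$\hat v_0=\tilde b+f_{-1},\qquad
\beta_j\hat v_{j+1}=(M-\alpha_j)\hat v_j-\gamma_j\hat v_{j-1}+f_j,$$
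where
$$\|f_{-1}\|=O(u),\qquad\|f_j\|\le\mathrm{poly}(n)\,u\,(\|\hat v_j\|+\|\hat v_{j-1}\|).$$
These terms include the rounding of the coefficients and of the numbers defining $E$ and $g$. The division by $\beta_j$ contributes only a relative error.

Define polynomials $q_{ji}(a)=y_i(\nabla_ap_j)$, which vanish for $i\ge j$. Apply $\nabla_a$ to (7), and use $\nabla_a(zp)=a\nabla_ap+p$. This gives
$$\beta_jq_{j+1,i}(a)=(a-\alpha_j)q_{ji}(a)-\gamma_jq_{j-1,i}(a)+\mathbf 1_{i=j}.$$
Induction on $j$ then yields the exact error formula
$$\hat v_j-p_j(M)\tilde b=p_j(M)f_{-1}+\sum_{i<j}q_{ji}(M)f_i.\tag{10}$$

Let $\lambda\in\Sigma$. Then $\mathbb D(\lambda,\rho)\subset Z^{+\rho}$, so $|p_j|\le4(k+1)$ on this disc and on $\mathcal N$. It follows that
$$\|\nabla_\lambda p_j\|_{\mathcal N}\le8(k+1)/\rho.$$
At nodes outside the disc this is immediate. At nodes inside it, it follows from the maximum principle. By (8) and (4), $\|q_{ji}(M)\|\le\mathrm{poly}(n/r)$.

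As long as the earlier errors are at most $1$, (9) bounds the earlier computed vectors. Then (10) bounds the next error by $\mathrm{poly}(n/r)\,u$, with the same polynomial for every $j$. For small enough $u$, this bound therefore holds for all $j$ by induction.

Sketch each $\hat v_j$ as it is produced, and round the result to fixed point. Collect these sketches in a matrix $Y$, and let $V=[p_j(M)\tilde b]_{j\le k}$. For a sufficiently small $u=1/\mathrm{poly}(n/r)$,
$$\|\widehat V-V\|\le\tau,\qquad\|Y-SV\|\le\tau,\qquad\text{where }\tau=\frac r{4\Gamma L}.\tag{11}$$

#### Step 4: form the next enclosure

For $p\in\mathcal P_k$ with $y=y(p)$, define
$$|p|_Y^2=\|Yy\|^2+\tau^2\|y\|^2.$$
From (4), (5), (9), (11) and $\|\tilde b\|\le2$, we get
$$\|p\|_\Sigma\le2\Gamma\|SVy\|\le2\Gamma(\|Yy\|+\tau\|y\|)\le3\Gamma|p|_Y,$$
$$|p|_Y\le\|SVy\|+2\tau\|y\|\le6\Gamma\|p\|_K.$$

Set
$$Z'=\{z\in\mathbb D(0,2):|p(z)|\le3\Gamma|p|_Y\text{ for all }p\in\mathcal P_k\}.$$
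The first inequality gives $\Sigma\subset Z'$. The second gives $\Phi_k\le18\Gamma^2$ on $Z'$.

With the row vector $\mathbf p(z)=(p_0(z),\dots,p_k(z))$, the condition defining $Z'$ is the single polynomial inequality
$$\mathbf p(z)(Y^*Y+\tau^2I)^{-1}\mathbf p(z)^*\le9\Gamma^2.$$
So $Z'$ is a $k$-enclosure.

The enclosure constant does not grow from stage to stage. Bit lengths do not grow either, because the nodes, the weights and the entries of $Y$ always have $O(\log(n/r))$ bits.

### 4.4 Completing the proof

Run stages with $k=\lceil m/2^i\rceil$ for $i=T-1,\dots,0$, where $T=\max(1,\lceil\log_2m\rceil)$. The first degree is at most $2$, each degree is at most twice the previous one, and their sum is at most $3m$. This gives the stated costs.

Theorem 1, the embedding (5), and the weights over all stages each fail with probability at most $0.01$. Parts 1 and 2 follow from (9) and (11) at the last stage.

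For part 3, suppose that $\|(M-\lambda)v\|\ge6\Gamma r\|v\|$ for all $\lambda\in\Sigma$ and $v\in\mathcal K_m(M,\tilde b)$. For $p\in\mathcal P_m$, (4) gives
$$6\Gamma r\,\|(\nabla_\lambda p)(M)\tilde b\|\le\|p(M)\tilde b-p(\lambda)\tilde b\|\le3\Gamma\|p(M)\tilde b\|.$$

The $l$-th Taylor coefficient of $p$ at $\lambda$ is $(\nabla_\lambda^lp)(\lambda)$. By iterating the last inequality and using (4), its modulus is at most $\Gamma(2r)^{-l}\|p(M)\tilde b\|$. Summing the series gives $\|p\|_K\le2\Gamma\|p(M)\tilde b\|$.

By (9), $\sigma_{\min}(V)\ge1/(2\Gamma L)$. By (11), $\sigma_{\min}(\widehat V)\ge1/(4\Gamma L)$. Together with part 1, this bounds $\kappa(\widehat V)$. $\square$

## 5. Proof of Theorem 4

It suffices to obtain the factor $1+O(\varepsilon)$. Run the algorithm of Section 4 with sketch accuracy $\varepsilon$ and
$$\delta=r=c_0\,\varepsilon\eta^4/m,$$
where $c_0$ is a small absolute constant.

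**Removing the perturbation.** Take a square grid of side $\eta/8$, and let $\Omega$ be the union of its closed cells that meet $\Lambda_{\eta/4}(A)$. Since $\sigma_{\min}(z-A)$ is $1$-Lipschitz in $z$ and in $A$,
$$K\subset\Lambda_{\eta/4}(A)\subset\operatorname{int}\Omega,\qquad\Omega^{+\eta/2}\subset\Lambda_\eta(A).$$

The boundary of $\Omega$ has length $O(1/\eta)$. On it, the resolvents of $A$ and $M$ have norm at most $8/\eta$. Cauchy's formula and the resolvent identity give, for every polynomial $f$,
$$\|f(M)\tilde b\|\le O(\eta^{-2})\|f\|_\Omega,\qquad
\|f(M)\tilde b-f(A)b\|\le O(\delta\eta^{-3})\|f\|_\Omega.\tag{12}$$

**The output.** For $a\in\mathbb C^{m+1}$ with $a_m=0$, let $q=\sum_ja_jp_j$. Let $y$ be the coefficient vector of $1-zq$. By (7), $y$ is an explicit affine function of $a$, and $Vy=\tilde b-MVa$. Solve exactly the small least-squares problem of minimizing
$$J(a)^2=\|Yy\|^2+\varepsilon^{-2}\big(\delta^2\|Ya\|^2+\tau^2\|y\|^2+\tau^2\|a\|^2\big).$$

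Run the recurrence once more, accumulating $\hat x=\sum_ja_j\hat v_j$. This takes at most $m$ further products with $A$. At no time does the algorithm need more than $O(n)$ floating-point numbers beyond the overhead.

By Step 3, after decreasing $u$ by a polynomial factor, $\|\hat x-Va\|\le\tau\|a\|$. Using (5) and (11),
$$\|b-A\hat x\|\le\|Vy\|+\delta\|Va\|+\tau\|a\|+\delta\le(1+O(\varepsilon))J(a)+\delta.\tag{13}$$

**Comparison with any polynomial.** Let $p=1-zq\in\mathcal P_m$, and put $P=1+\|p\|_{\Lambda_\eta(A)}$. Lemma 7(a), applied on $\Omega^{+\eta/2}$, gives $\|q\|_\Omega\le16mP/\eta$.

Let $y'$ and $a'$ be the coefficient vectors of $p$ and $q$. By (9) and $\tau L\le\delta$,
$$\tau\|y'\|\le\delta P,\qquad\tau\|a'\|\le16m\delta P/\eta.$$
Minimality of $a$, together with (5), (11) and (12), gives
$$J(a)\le J(a')\le(1+\varepsilon)\|p(A)b\|+O\Big(\frac{m\delta}{\varepsilon\eta^3}\Big)P.$$
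The last term is $O(c_0)\,\eta P$. Substituting in (13) and choosing $c_0$ small proves the theorem. $\square$

## 6. The perturbation is necessary

The following proposition shows that no choice of shadow vector, or of any other short-recurrence coefficients, can give the conditioning bound of Theorem 2 for all unperturbed inputs.

**Proposition 8.** Let $s\ge2$ and $k=s+2$. Let $Z$ be the lower shift matrix on $\mathbb C^n$, and put $A=(Z+2(Z^T)^k)/3$ and $b=e_1$. Let $m<n$ be even.

Suppose that $v_1,\dots,v_i$ span $\mathcal K_i(A,b)$ for each $i\le m+1$, and that $Av_i\in\operatorname{span}(v_{i-s+2},\dots,v_{i+1})$ for each $i\le m$. Then
$$\kappa([v_1,\dots,v_m])\ge2^{m/(4s+12)-1}.$$

*Proof.* Write $m=2j$. We may assume $j\ge k$, since otherwise the bound is trivial. Let $A_i$ be the leading $i\times i$ block of $3A$.

For $1\le a\le k$, consider the vector $\sum_{l\ge0}(-\frac12)^le_{a+(k+1)l}$, truncated to $\mathbb C^j$. Its image under $A_j$ telescopes to at most one nonzero entry, of modulus at most $t=2^{2-j/(k+1)}$. These $k$ vectors have disjoint supports and norms at least $1$, and their images have disjoint supports. So $A_j$ has at least $k$ singular values that are at most $t$.

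On the other hand, the $m\times m$ block of $2(Z^T)^k$ has $m-k$ singular values equal to $2$, and $\|Z\|\le1$. So $A_m$ has at most $k$ singular values below $1$.

Since $\mathcal K_i(A,b)=\operatorname{span}(e_1,\dots,e_i)$, the first $m$ rows of $[v_1,\dots,v_m]$ form an upper triangular matrix $V$ with the same condition number $\kappa$. Its diagonal $j\times j$ blocks $V_1$ and $V_2$ have condition number at most $\kappa$.

By the recurrence, $G=V^{-1}A_mV$ has upper bandwidth $s-2$ outside its last column. So its upper right $j\times j$ block has rank at most $s-1$. Also, deleting one entry of $A_m$ makes it block upper triangular, with both diagonal blocks equal to $A_j$. Hence $G$ is a rank-one perturbation of a block upper triangular matrix whose off-diagonal block has rank at most $s$. Therefore
$$\operatorname{rank}\Big(G-\big(V_1^{-1}A_jV_1\oplus V_2^{-1}A_jV_2\big)\Big)\le s+1.$$

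The direct sum has at least $2k$ singular values that are at most $\kappa t$. So $G$ has at least $2k-s-1=k+1$ such singular values, and $A_m$ has at least $k+1$ singular values that are at most $\kappa^2t$. This forces $\kappa^2t\ge1$, which is the claim. $\square$
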